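\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand\RR{\mathbb{R}}
\newcommand\A{\mathbb{A}}
\newcommand\GG{\mathbf{G}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Symp{\mathrm{Sp}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\tr{\operatorname{tr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\fh{\mathfrak{h}}
\newcommand\eps{\varepsilon}

\title{The optimal sup-norm bound for cohomological forms of large $K$-type}
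\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact congruence hyperbolic manifold of simple type and odd dimension at least $7$, we prove the optimal bound $\|\Phi\|_\infty\ll\ell^\eps\|\Phi\|_2$ for every vector-valued Hecke eigenform $\Phi$ occurring in the first cohomology with coefficients. Here $\ell$ is the highest weight of the minimal $K$-type. In odd dimensions at least $9$, the mass of $\Phi$ equidistributes with a power saving down to the Planck scale. For $\SO(p,q)$ with $p-q\geq 6$ even, the exact sup-norm exponent of the corresponding family is $\max(0,(q-2)/4)$, so every multiple of $1/4$ occurs. The main tool is a mean square bound for Siegel theta series that is uniform in a harmonic coefficient of large degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The sup-norm problem}
Iwaniec and Sarnak \cite{IS} proved that a Hecke--Maa{\ss} form $\phi$ of eigenvalue $\lambda$ on a compact arithmetic surface satisfies $\|\phi\|_\infty\ll\lambda^{5/24+\eps}\|\phi\|_2$, and they conjectured the bound $\lambda^\eps$. In higher dimension some eigenforms do grow like a power \cite{RS,BM}, and Sarnak's purity conjecture \cite{Sa} predicts that the exponents are quantized. Amplification has given power savings over the local bound in many settings, but it stops well short of the conjectured exponents.

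Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM1} posed the problem for vector-valued forms whose minimal $K$-type $\tau_\ell$ has growing dimension. For $\SL_2(\mathbb{Z}[i])\backslash\SL_2(\mathbb{C})$ they showed that the sup-norm on a compact set exceeds the $L^2$-norm by a factor $O(\ell^{5/6+\eps})$, and in \cite{BHMM2} they obtained a power saving for $\GL(n)$. They also asked \cite[Remark~1]{BHMM1} whether purity has an analogue in the $K$-aspect, and whether several layers of power growth occur. For holomorphic forms of weight $2\ell$, Khayutin and Steiner \cite{KS} obtained the factor $\ell^{1/4+\eps}$.

We determine the true exponent for the higher-dimensional analogues of holomorphic forms. On hyperbolic manifolds it is $0$.

\subsection{Cohomological forms with large $K$-types}
Let $F$ be a totally real field of degree $d\geq2$. Let $V$ be a quadratic space over $F$ that has signature $(p,q)$, $q\geq1$, at one real place $v_0$ and is positive definite at the others. Put $G=\SO_0(p,q)$ and $K=\SO(p)\times\SO(q)$. Let $\Gamma\subset\SO(V)$ be the congruence subgroup defined by a product of local compact open subgroups. We assume that $\Gamma$ is neat and has trivial spinor norm; every congruence subgroup contains such a group. Then $M=\Gamma\backslash G/K$ is a compact manifold, and we normalize its volume to be $1$.

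Let $\tau_\ell$ be the representation of $K$ on the space $\cH_\ell\subset L^2(S^{p-1})$ of spherical harmonics of degree $\ell$. For $\ell\geq q$, let $E_\ell$ be the representation of $G$ on harmonic polynomials of degree $\ell-q$ on $\RR^{p,q}$. We denote by $\cA_\ell$ the space of smooth functions
\[\Phi:\Gamma\backslash G\to\cH_\ell,\qquad\Phi(hk)=\tau_\ell(k^{-1})\Phi(h),\]
that have the same Casimir eigenvalue as $E_\ell$. The Hermitian norm $|\Phi|$ is a function on $M$. We call $\Phi$ a \emph{Hecke eigenform} if it is an eigenfunction of the spherical Hecke algebra of $\GG=\mathrm{Spin}(V)$ at almost all places.

By \cite{VZ}, the elements of $\cA_\ell$ are the vector-valued forms of minimal $K$-type attached to the cohomological representation with Levi subgroup $\SO(2)\times\SO_0(p-2,q)$ and coefficients $E_\ell$. For $q=1$, the manifold $M$ is hyperbolic of dimension $p$, and $\cA_\ell\simeq H^1(M,E_\ell)$. The case $(p,q)=(2,1)$ gives holomorphic forms of weight $2\ell$ and their conjugates. The case $(3,1)$ gives the archimedean type studied in \cite{BHMM1}, with spectral parameter $0$.

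\subsection{Main results I: sup-norms}

\begin{theorem}\label{thm1}
Let $q=1$, and let $p\geq7$ be odd. Every Hecke eigenform $\Phi\in\cA_\ell$ satisfies
\[\|\Phi\|_\infty\ll_{\eps,M}\ell^\eps\|\Phi\|_2.\]
\end{theorem}

To our knowledge, this is the first bound of the strength conjectured by Iwaniec and Sarnak for an infinite family of Hecke eigenforms on a compact manifold of negative curvature. It is a special case of the next result.

\begin{theorem}\label{thm2}
Let $p-q\geq6$ be even, and let $\ell$ be sufficiently large. Put $e(q)=\max(0,(q-2)/4)$. Then $\cA_\ell\neq0$, and
\begin{align}
\label{main-hecke}\ell^{e(q)}&\ll\max_{\Phi\in\cA_\ell\textup{ Hecke eigenform}}\frac{\|\Phi\|_\infty}{\|\Phi\|_2}\ll_\eps\ell^{e(q)+\eps},\\
\label{main-all}\ell^{q/4}&\ll\max_{0\neq\Phi\in\cA_\ell}\frac{\|\Phi\|_\infty}{\|\Phi\|_2}\ll_\eps\ell^{q/4+\eps}.
\end{align}
\end{theorem}

Thus the extremal exponent of each family lies in $\frac14\mathbb{Z}$, and every nonnegative multiple of $1/4$ occurs. This answers the question of \cite{BHMM1} about layers of power growth, on the groups $\SO(p,q)$. By \eqref{main-all}, Theorem~\ref{thm1} fails without the Hecke condition.

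\subsection{Main results II: equidistribution}
In dimension at least $9$, the upper bound becomes an asymptotic formula.

\begin{theorem}\label{thm3}
Let $q=1$, and let $p\geq9$ be odd. For every $\eta>0$ there are $\delta>0$ and sets $\mathcal{Z}_\ell\subset M$ of $O(\ell^\eta)$ points such that every Hecke eigenform $\Phi\in\cA_\ell$ with $\|\Phi\|_2=1$ satisfies
\begin{equation}\label{pointwise}
|\Phi(z)|^2=1+O(\ell^{-\delta})\qquad\text{if }\operatorname{dist}(z,\mathcal{Z}_\ell)\geq\ell^{-1/2+\eta}.
\end{equation}
Moreover, the mean of $|\Phi|^2$ over any ball of radius at least $\ell^{-1/2+\eta}$ is $1+O(\ell^{-\delta})$.
\end{theorem}

Mass equidistribution in the weight aspect is due to Holowinsky and Soundararajan \cite{HS} on the modular surface. Marshall \cite{Ma} extended it to cohomological forms on $\GL_2$ that satisfy the Ramanujan bound. These proofs use the cusps and save a power of $\log\ell$. For other families of lifts, see \cite{JLS} (under GRH) and \cite{FS}.

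\begin{remark}
The forms in Theorems~\ref{thm1}--\ref{thm3} are non-tempered lifts from $\SL_2$, and $\dim\cA_\ell\ll\ell$. Our argument does not reach hyperbolic manifolds of dimension $3$ or $5$, so it does not improve the exponent of \cite{BHMM1} on $\SL_2(\mathbb{C})$. For odd $p-q$ the lifts come from half-integral weight, where we have no analogue of Lemma~\ref{cusp}.
\end{remark}

\begin{remark}
That the lifts exhaust $\cA_\ell$ is a theorem of Bergeron, Millson and Moeglin \cite{BMM}. It rests on Arthur's classification, whose remaining inputs are treated in \cite{AGIKMS,HD}. We use it only in Lemma~\ref{span}. Without it, all our results hold for the Hecke-stable subspace of $\cA_\ell$ spanned by the series \eqref{poincare}.
\end{remark}

\subsection{Theta series with harmonic coefficients}
Let $\theta_Y(g,h)$ be the Siegel theta series on $\SL_2\times G$ with coefficient $Y\in\cH_\ell$, and let $\cF_T$ be the part of $\SL_2(F)\backslash\SL_2(\A)$ of height at most $T$; see \S\ref{prelim} for the definitions. If $\Phi$ is the lift of $f$, then $|\Phi(h)|$ is the maximum of $|\langle\theta_Y(\cdot,h),f\rangle|$ over unit vectors $Y$. We therefore need a bound for every $Y$ and every $h$.

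\begin{theorem}\label{thm4}
Let $p-q\geq6$ be even, and let $\Omega\subset G$ be compact. For every unit vector $Y\in\cH_\ell$, every $h\in\Omega$ and $1\leq T\leq\infty$, we have
\[\int_{\cF_T}|\theta_Y(g,h)|^2\,dg\ll_\eps\ell^{p-3+\eps}\min(T,\ell)^{q/2}.\]
\end{theorem}

The factor $\ell^{p-3}$ is exactly the one in the Rallis inner product formula. The factor $T^{q/2}$ has to be weighed against the mass of $f$ above height $T$, which for a Hecke eigenform is about $1/T$. This explains the exponent $e(q)$.

Bounding sup-norms by $L^2$-norms of theta series is an idea of Steiner \cite{St} and Khayutin--Steiner \cite{KS}. The new step is to dominate the projection onto $\cH_\ell$ by the heat operator of the harmonic oscillator. By Mehler's formula its kernel is a Gaussian, so all $Y$ are controlled at once by one Gaussian theta series of genus two. We bound this series by a height function, in the tradition of \cite{BGHM,MW}, and we integrate the height by the unfolding of the doubling method \cite{GPR}. Above height $\ell^{1/2}$ we use a large sieve on the sphere instead. The lower bounds follow the counting scheme of \cite{RS,BM}.

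\subsection{Notation}
We put $N=p+q$ and $w=(p-q)/2$, and assume that $w\geq3$ is an integer and that $\ell$ is large. Implied constants and the small constants $c>0$ may depend on $V$, $\Gamma$, $\Omega$, $\eps$, $\eta$, $\delta$ and on fixed Schwartz--Bruhat functions. The value of $\eps$ may change from line to line. We write $\cO$ for the integers of $F$, and $Q(x)=(x,x)/2$. For a vector $x$, we denote by $|x|$ its Euclidean norm at $v_0$ and by $|x|_*$ its Euclidean norm over all other real places. When $h\in\Omega$ is understood, $x_+\in\RR^p$ and $x_-\in\RR^q$ are the components of $h^{-1}x$. By the product formula, the nonzero vectors of a fixed $\cO$-lattice satisfy
\begin{equation}\label{product}|x|\cdot|x|_*^{d-1}\gg1.\end{equation}

\section{Preliminaries}\label{prelim}

\subsection{Heights}
Let $r\in\{1,2\}$, and let $\Symp_{2r}$ act on row vectors. Put $m(a)=\diag(a,{}^ta^{-1})$ and $n(u)=\left(\begin{smallmatrix}1&u\\&1\end{smallmatrix}\right)$. Real matrices are embedded at $v_0$ unless we say otherwise. The adelic norm $\|\cdot\|$ is the product of the Euclidean norms at the real places and the maximum norms at the finite places. For $g\in\Symp_{2r}(\A)$ and a Lagrangian $\Lambda\subset F^{2r}$ with basis $\lambda_1,\dots,\lambda_r$, set
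\[H(\Lambda,g)=\|\lambda_1g\wedge\dots\wedge\lambda_rg\|^{-2},\qquad\hgt(g)=\max_\Lambda H(\Lambda,g).\]
By reduction theory there is $\gamma\in\Symp_{2r}(F)$ with
\begin{equation}\label{siegel}
\gamma g=m\bigl(\diag(\sqrt{y_1},\dots,\sqrt{y_r})\bigr)\kappa,\qquad y_j\geq1,\qquad\hgt(g)\asymp y_1\cdots y_r,
\end{equation}
where $\kappa$ lies in a fixed compact set. For $r=1$ and $\sigma>1$, the Eisenstein series $E(g,\sigma)=\sum_\Lambda H(\Lambda,g)^\sigma$ satisfies $E(g,\sigma)\asymp\hgt(g)^\sigma$, and the complement of $\cF_T=\{\hgt\leq T\}$ has volume $O(1/T)$.

At a finite place $v$, the matrices in $\SL_2(F_v)$ of norm $(\mathrm{N}v)^j$ have volume at most $2(\mathrm{N}v)^{2j}$ when $\SL_2(\cO_v)$ has volume $1$. Hence
\begin{equation}\label{euler}
\int_{\SL_2(\A_f)}\|b\|^{-2\sigma}\,db<\infty,\qquad\sigma>3/2.
\end{equation}

\subsection{The theta lift}
Let $\psi$ be the character of $F\backslash\A$ that equals $e^{2\pi iu}$ at the real places. As $N$ is even, the Weil representation $\omega$ on $\cS(V(\A)^r)$ is a representation of $\Symp_{2r}(\A)$. The series
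\[\theta(g,h;\Psi)=\sum_{X\in V^r}(\omega(g)\Psi)(h^{-1}X)\]
is left invariant under $\Symp_{2r}(F)\times\GG(F)$.

Let $r=1$, $\fh\in\cS(\RR^p)$ and $\varphi\in\cS(V(\A_f))$. We write $\theta(g,h;\fh,\varphi)$ when $\Psi$ is the product of $\fh$, $\varphi$, and the $L^2$-normalized standard Gaussians on $\RR^q$ and at the other real places. For $Y\in\cH_\ell$ put
\[\fh_Y(x)=Y(x/|x|)\rho(|x|),\qquad\rho(a)=C_\ell\,a^\ell e^{-\pi a^2},\qquad\int_0^\infty\rho(a)^2a^{p-1}\,da=1,\]
and $\theta_Y(g,h)=\theta(g,h;\fh_Y,\varphi)$. This series has weight $k=\ell+w$ at $v_0$ and weight $N/2$ at the other real places. Let $\cC_\ell$ be the space of holomorphic cusp forms on $\SL_2(F)\backslash\SL_2(\A)$ of these weights and of any level. The theta lift of $f$ is
\[\Theta(f,\varphi)(h)=\sum_Y\langle\theta_Y(\cdot,h),f\rangle\,Y,\]
where $Y$ runs through a real orthonormal basis of $\cH_\ell$. It does not change if we translate both $f$ and $\varphi$ by the same element of $\SL_2(\A_f)$.

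Let $K_f=\prod K_v\subset\GG(\A_f)$ be the preimage of the compact open subgroup defining $\Gamma$. By strong approximation, functions on $\Gamma\backslash G$ are the functions on $\GG(F)\backslash\GG(\A)$ fixed by $K_f$ and the compact real factors.

\subsection{The inner product formula}
The space $V$ is anisotropic and $N>6$, so the Rallis inner product formula \cite{Ra2,Li2} applies. For $f,f'\in\cC_\ell$ it gives
\begin{equation}\label{rallis}
\langle\Theta(f,\varphi),\Theta(f',\varphi')\rangle=c_\ell\int_{\SL_2(\A_f)}\langle\omega(g)\varphi,\varphi'\rangle\overline{\langle g\cdot f,f'\rangle}\,dg,\qquad c_\ell\asymp\ell^{p-3}.
\end{equation}
Indeed, at $m(e^a)$ the normalized matrix coefficients of the Schwartz function and of $f$ are $(\cosh a)^{-\ell-N/2}$ and $(\cosh a)^{-k}$. Hence $c_\ell$ is a constant multiple of
\[\dim\cH_\ell\int_0^\infty(\cosh a)^{-2\ell-p}\sinh2a\,da=\frac{2\dim\cH_\ell}{2\ell+p-2}.\]

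The formula is usually stated for $\mathrm{O}(V)$, but the underlying Siegel--Weil integral of genus two is the same over $\GG$. To see this, twist it by an automorphic character $\chi$ that is trivial on the image of $\GG(\A)$, and unfold. The orbit of $X$ contributes only if $\chi$ is trivial on the adelic orthogonal group of $X^\perp$. As $\dim X^\perp\geq3$, this group realizes all determinants and spinor norms at every finite place. So $\chi$ is trivial at the finite places, and then everywhere by weak approximation.

\subsection{Mass in the cusps}

\begin{lemma}\label{cusp}
Let $f\in\cC_\ell$ have fixed level, and let it be an eigenfunction of the spherical Hecke algebra of $\SL_2$ at almost all places. Then $\int|f|^2\hgt\ll\ell^\eps\|f\|_2^2$.
\end{lemma}

\begin{proof}
We first pass to $\GL_2$. Let $f$ have principal level $\mathfrak{n}$. By \cite{Ch} there is $\mathfrak{m}\subset\mathfrak{n}$ such that every totally positive unit $\equiv1\pmod{\mathfrak{m}}$ is the square of a totally positive unit $\equiv1\pmod{\mathfrak{n}}$. Hence $\tilde f(z\gamma g\kappa)=f(g)$ is well defined, where $z$ is a totally positive archimedean scalar, $\gamma\in\GL_2(F)$, $g\in\SL_2(\A)$, and $\kappa\in\GL_2(\widehat\cO)$ is $\equiv1\pmod{\mathfrak{m}}$. Extended by zero, $\tilde f$ is a holomorphic cusp form of level $\mathfrak{m}$, and it suffices to prove the bound for $\tilde f$.

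The cuspidal representations $\pi$ occurring in $\tilde f$ have the same adjoint lift at almost all places. By \cite[Theorem~4.1.2]{Ram} they are character twists of each other. The twisting characters are unramified outside $\mathfrak{m}$, and their squares are ray class characters modulo $\mathfrak{m}$. So there are $O(1)$ of them, and we may assume that $\tilde f$ lies in one $\pi$.

Let $S$ consist of the real places and the divisors of $\mathfrak{m}$ and of the different. Let $W_S$ be the $S$-part of the Whittaker function of $\tilde f$. Rankin--Selberg unfolding gives
\[\int|\tilde f|^2E(\cdot,\sigma)=\frac{L^S(\sigma,\pi\times\tilde\pi)}{\zeta_F^S(2\sigma)}I(\sigma),\qquad I(\sigma)=\iint|W_S(\diag(y,1)\kappa)|^2|y|^{\sigma-1}\,d^\times y\,d\kappa,\]
where $y\in F_S^\times$ and $\kappa$ runs over the maximal compact subgroup. The residue at $\sigma=1$ gives $\|\tilde f\|_2^2\asymp L^S(1,\pi,\mathrm{Ad})I(1)$. At the finite places of $S$ the integrand is supported on $|y|_v\ll1$, and at the real places we have gamma integrals. Therefore
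\[I(1+\eps)\ll\frac{\Gamma(k+\eps)}{\Gamma(k)}I(1)\ll\ell^\eps I(1).\]
The lemma follows from the standard bounds $L^S(1+\eps,\pi\times\tilde\pi)\ll\ell^\eps$ \cite{Br} and $L^S(1,\pi,\mathrm{Ad})\gg\ell^{-\eps}$ \cite{HL,BH}.
\end{proof}

\section{Reduction to theta series}

\subsection{Poincar\'e series}
Let $Z_u\in\cH_\ell$ be the unit zonal harmonic with pole in the direction $u\in\RR^p$. For $x\in V$ with $Q(x)$ totally positive, put (cf.\ \cite{RSch})
\begin{equation}\label{poincare}
P_x(h)=\sum_{x'\in\Gamma x}\Xi(h^{-1}x'),\qquad\Xi(x_+,x_-)=\Bigl(\frac{|x_+|^2}{|x_+|^2-|x_-|^2}\Bigr)^{-(\ell+p-2)/2}Z_{x_+}.
\end{equation}

\begin{lemma}\label{span}
The series $P_x$ span $\cA_\ell$. Each of them equals $\Theta(f,\varphi)$ for some $f\in\cC_\ell$ and some $K_f$-invariant $\varphi$.
\end{lemma}

\begin{proof}
View $Y\in\cH_\ell$ as a homogeneous polynomial. On the hyperboloid $Gx$, the coordinates of $\Xi$ are multiples of $Y(x_+)|x_+|^{2-p-2\ell}$. This function is killed by the Laplacian of $\RR^{p,q}$ and is homogeneous of degree $j=2-p-\ell$. So its Casimir eigenvalue is $j(j+N-2)$, which takes the same value at $j=\ell-q$. Thus $P_x\in\cA_\ell$.

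Suppose that $\Phi\in\cA_\ell$ is orthogonal to every $P_x$. The average of $\Phi$ over $\Gamma_x\backslash G_x$ is a bounded $K$-equivariant Casimir eigenfunction on the hyperboloid. It equals $Z_{x_+}$ times a solution of a second order ordinary differential equation with exponents $2-p-\ell$ and $\ell-q>0$ at infinity. It is therefore a multiple of $\Xi$, and unfolding $\langle\Phi,P_x\rangle=0$ shows that it vanishes. Hence the harmonic form attached to $\Phi$ pairs to zero with every special cycle of codimension $q$ with coefficients in $E_\ell$. By \cite[Theorem~1.14]{BMM} with $n=1$, the projections of these cycles span the part of $H^q(M,E_\ell)$ given by $\cA_\ell$ whenever $p>2$ and $N>4$. So $\Phi=0$.

For the second claim put $\mu=Q(x)$. Let $\varphi$ be the indicator of a $K_f$-invariant compact open set that meets the adelic quadric $Q=\mu$ in $K_fx$. By Witt's theorem and the surjectivity of the spinor norm of $x^\perp$, the group $\GG(F)$ is transitive on the rational quadric. Strong approximation for $\mathrm{Spin}(x^\perp)$ then gives $V\cap K_fx=\Gamma x$.

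Let $f\in\cC_\ell$ be the holomorphic Poincar\'e series of index $\mu$ and sufficiently deep level. It converges because all weights exceed $2$. On unfolding, $\langle\theta_Y(\cdot,h),f\rangle$ becomes a nonzero constant times
\[\sum_{x'\in\Gamma x}Y(x'_+)\int_0^\infty y^{\ell+p/2-1}e^{-2\pi y|x'_+|^2}\,\frac{dy}{y}.\]
Thus $\Theta(f,\varphi)$ is a nonzero multiple of $P_x$.
\end{proof}

\subsection{A bounded inverse of the lift}
Lemma~\ref{span} controls neither the level nor the norm of $f$. The next lemma controls both.

\begin{lemma}\label{invert}
There are $K_f$-invariant functions $\varphi_1,\dots,\varphi_J$ and a level, all independent of $\ell$, with the following property. Every $\Phi\in\cA_\ell$ can be written as
\[\Phi=\sum_{j\leq J}\Theta(f_j,\varphi_j),\qquad\sum_{j\leq J}\|f_j\|_2^2\ll\ell^{3-p}\|\Phi\|_2^2,\]
with $f_j\in\cC_\ell$ of that level. If $\Phi$ is a Hecke eigenform, the $f_j$ satisfy the hypothesis of Lemma~\ref{cusp}. In particular, $\dim\cA_\ell\ll\ell$.
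\end{lemma}

\begin{proof}
Fix a $K_f$-stable lattice $L\subset V$. Choose a finite set $S$ of finite places outside of which $v$ is odd, $\psi_v$ is unramified, $L_v$ is unimodular and $K_v=\mathrm{Spin}(L_v)$. As $N/2>3$, by \eqref{euler} we may enlarge $S$ so that
\begin{equation}\label{tail}
\int_{\SL_2(\A_f^S)}\|g\|^{-N/2}\,dg\leq3/2.
\end{equation}

\emph{Step 1: finite generation.} Let $v$ be finite, with uniformizer $\varpi$. There is $a\geq1$ such that primitive $x,x'\in L_v$ with $Q(x)=Q(x')$ and $x\equiv x'\pmod{\varpi^a}$ lie in one $K_v$-orbit. This follows from compactness, because $(h,x)\mapsto(x,hx)$ is a submersion to the variety of pairs of nonzero vectors of equal norm. So on each primitive coset $C$ of $\varpi^aL_v$, a $K_v$-invariant Schwartz function is a finite combination of the functions $\psi(uQ(x))$. Using dilations, we see that $\cS(V_v)^{K_v}$ lies in the $\SL_2(F_v)$-span of $1_{L_v}$ and the finitely many $1_C$. For $v\notin S$, Witt's theorem over $\cO_v$ makes the congruence unnecessary, and $1_{L_v}$ alone suffices.

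\emph{Step 2: the mixed model.} Let $v\in S$. As $N\geq8$, the space $V_v$ is the sum of two hyperbolic planes and a space $V_0$. A partial Fourier transform identifies $\cS(V_v)$ with the $\cS(V_0)$-valued Schwartz functions on $2\times2$ matrices $D$ (cf.\ \cite{Li1}). Here $g\in\SL_2(F_v)$ acts by $D\mapsto Dg$ and by the Weil representation of $V_0$, and a root subgroup $u(b)$ of $\GG(F_v)$ acts by the scalar $\psi(b\det D)$.

Let $e_v$ be the average over $K_v$, and let $e_v'$ be the average over $u(\varpi^{-n}\cO_v)$. By strong approximation, the orthogonal complement of the constants in $L^2(\GG(F)\backslash\GG(\A))$ has no $\GG(F_v)$-fixed vector. As $\GG(F_v)$ has rank at least $2$, the matrix coefficients of $K_v$-fixed unit vectors in this space tend to zero uniformly \cite{Oh}. We fix $n$ so that $\|e_ve_v'e_v\|\leq1/2$ on this space.

The operator $1-e_v'$ removes the part of a function where $\det D$ is small, so its image consists of functions with compact support in $\GL_2(F_v)$. This group is the disjoint union of the open sets $\mathcal{D}g$, where $\mathcal{D}=\diag(1,F_v^\times)\SL_2(\cO_v)$ and $g\in\SL_2(\cO_v)\backslash\SL_2(F_v)$. By Step~1, $(1-e_v')\cS(V_v)^{K_v}$ lies in the $\SL_2(F_v)$-span of a finite-dimensional $\SL_2(\cO_v)$-stable space $W_v$ of functions supported in $\mathcal{D}$. The matrix coefficients of $W_v$ vanish outside $\SL_2(\cO_v)$.

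\emph{Step 3: the norm.} Let $\xi_1,\dots,\xi_J$ be an orthonormal basis of $\bigotimes_{v\in S}W_v\otimes\bigotimes_{v\notin S}1_{L_v}$. Consider tuples $f_j\in\cC_\ell$ for which $\sum\bar f_j\otimes\xi_j$ is $\SL_2(\widehat\cO)$-invariant. Such $f_j$ have a fixed level. For $v\notin S$, the matrix coefficient of $1_{L_v}$ has modulus $\|g\|_v^{-N/2}$. So \eqref{rallis}, \eqref{tail} and Step~2 give
\begin{equation}\label{coercive}
\Bigl\|\sum_j\Theta(f_j,\xi_j)\Bigr\|_2^2\geq\frac{c_\ell}2\sum_j\|f_j\|_2^2.
\end{equation}
Given $\Phi\in\cA_\ell$, put
\[\Phi_1=\prod_{v\in S}(1-e_ve_v'e_v)^{-1}\Phi\in\cA_\ell,\qquad\Phi_2=\prod_{v\in S}(1-e_v')\Phi_1.\]
Then $\|\Phi_2\|_2\leq2^{|S|}\|\Phi\|_2$ and $\Phi=\prod_{v\in S}e_v\Phi_2$. Lemma~\ref{span} and Steps~1--2 show that $\Phi_2=\sum\Theta(f_j,\xi_j)$ for some $f_j\in\cC_\ell$. Averaging over $\SL_2(\widehat\cO)$ makes the tuple invariant, so \eqref{coercive} applies. This proves the first claim with $\varphi_j=\prod_{v\in S}e_v\xi_j$. The last claim follows, since the forms of fixed level in $\cC_\ell$ span a space of dimension $O(\ell)$.

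\emph{Step 4: Hecke operators.} For $v\notin S$, the spherical Hecke algebra of $\SO(V_v)$ acts on $1_{L_v}$ through that of $\SL_2(F_v)$ \cite{Ra1}. The Satake parameter $\{\alpha,1,\alpha^{-1}\}$ corresponds to one consisting of $\alpha^{\pm1}$, times a fixed sign, and further entries independent of $\alpha$, the largest of which has modulus $(\mathrm{N}v)^{N/2-2}$. The Hecke algebra of $\GG(F_v)$ determines this parameter up to a common sign. For a unitary representation we have $|\alpha^{\pm1}|\leq\mathrm{N}v<(\mathrm{N}v)^{N/2-2}$. So the largest entry determines the sign, and hence the pair $\alpha^{\pm1}$.

If $\Phi$ is a Hecke eigenform, so is $\Phi_2$. By the injectivity in \eqref{coercive}, the tuple $(f_j)$ is an eigenvector of the transferred operators. Hence all cuspidal representations occurring in it have the same Satake parameters at almost all places.
\end{proof}

\section{Proof of Theorem~\ref{thm4}}

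\subsection{Gaussian theta series}
Let $r\in\{1,2\}$. For $Z$ in the Siegel upper half-space of genus $r$, put $\mathfrak{g}_Z(\xi)=\det(2\operatorname{Im}Z)^{1/4}e^{\pi iZ[\xi]}$, where $Z[\xi]=\xi Z\,{}^t\xi$. For $s\in\Symp_{2r}(\RR)$, let $\Psi_s\in\cS(V(\A)^r)$ have the component
\[\prod_{j\leq p}\mathfrak{g}_{s\cdot i}(X_j)\prod_{j>p}\overline{\mathfrak{g}_i(X_j)}\]
at $v_0$, where $X_j\in\RR^r$ are the rows of $X\in\RR^{N\times r}$. Its other components are the standard Gaussians and a fixed Schwartz--Bruhat function.

Suppose that $gs$ has the reduced shape in \eqref{siegel}. Put $B_+=\operatorname{Im}(gs\cdot i)$ and $B_-=\operatorname{Im}(g\cdot i)$ at $v_0$. Then $B_+\asymp\diag(y_j)\gg1$, and $g$ is bounded away from the place $v_0$. The Weil representation takes $\mathfrak{g}_Z$ to a unimodular multiple of $\mathfrak{g}_{g\cdot Z}$. So the terms of $\theta(g,h;\Psi_s)$ are supported on $\cL^r$ for a fixed lattice $\cL$, and they are
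\begin{equation}\label{terms}
\ll(\det B_+)^{p/4}(\det B_-)^{q/4}e^{-\mathfrak{q}(X)},\qquad\mathfrak{q}(X)=\pi\sum_{j\leq p}B_+[X_j]+\pi\sum_{j>p}B_-[X_j]+c|X|_*^2.
\end{equation}
Here $X_j$ are the rows of $h^{-1}X$. We also have
\begin{equation}\label{dual}
B_+^{-1}[\zeta]=|(0,\zeta)gs|^2,\qquad B_-^{-1}[\zeta]=|(0,\zeta)g|^2.
\end{equation}
Hence the eigenvalues $\beta_j$ of $B_+B_-^{-1}$ lie between $\|s\|^{-2}$ and $\|s\|^2$, where $\|s\|$ is the operator norm.

\begin{lemma}\label{majorant}
For all $g\in\Symp_{2r}(\A)$, $s\in\Symp_{2r}(\RR)$ and $h\in\Omega$,
\[\theta(g,h;\Psi_s)\ll\|s\|^{rq/2}\hgt(gs)^{w/2}\cN(g,s)^q,\qquad\cN(g,s)=\sum_{\lambda\in F^{2r}}\Upsilon(\lambda g)e^{-c|\lambda gs|^2}.\]
Here $\Upsilon$ is a fixed product of Gaussians at the real places and the indicator of a compact open set.
\end{lemma}

\begin{proof}
Both sides are left $\Symp_{2r}(F)$-invariant, so we may use \eqref{terms}. Choose an $F$-basis $b_1,\dots,b_N$ of $V$ whose first $p$ vectors span a totally positive subspace $V'$. Write $X=\sum b_j\otimes\xi_j$, with $\xi_j\in\mathfrak{a}^r$ for a fixed fractional ideal $\mathfrak{a}$.

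On $V'$ we have $|x_+|\gg|x|$. Since $B_+\gg1$, it follows that $\mathfrak{q}(X)\gg|X|^2+|X|_*^2$ on $(V')^r$. Therefore the sum of $e^{-\mathfrak{q}(X)/2}$ over $\xi_1,\dots,\xi_p$ is $O(1)$, uniformly in the other $\xi_j$.

Put $B_0=(B_+^{-1}+B_-^{-1})^{-1}$. Since $B_0\leq B_\pm$, we have $\mathfrak{q}(X)\gg\sum_{j>p}(B_0[\xi_j]+|\xi_j|_*^2)$. Consequently
\[\sum_Xe^{-\mathfrak{q}(X)}\ll\Bigl(\sum_{\xi\in\mathfrak{a}^r}e^{-c(B_0[\xi]+|\xi|_*^2)}\Bigr)^q\ll\bigl((\det B_0)^{-1/2}\cN(g,s)\bigr)^q,\]
where the last step is Poisson summation together with \eqref{dual}. Finally,
\[\frac{(\det B_+)^{p/4}(\det B_-)^{q/4}}{(\det B_0)^{q/2}}=(\det B_+)^{w/2}\prod_{j\leq r}\bigl(\beta_j^{1/2}+\beta_j^{-1/2}\bigr)^{q/2}\ll\hgt(gs)^{w/2}\|s\|^{rq/2}.\qedhere\]
\end{proof}

For $r=1$, it is immediate from \eqref{siegel} that
\begin{equation}\label{short}\sum_{\lambda\in F^2}\Upsilon(\lambda g)\ll\hgt(g)^{1/2}.\end{equation}

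\begin{lemma}\label{count}
Let $\cL\subset V$ be a fixed lattice. For $A,R\geq1$, $\mu\in F$ and $h\in\Omega$,
\[\#\{x\in\cL:Q(x)=\mu,\ |x_+|\leq A,\ |x_-|\leq R,\ |x|_*\leq R\}\ll R^{O(1)}A^{p-2}.\]
\end{lemma}

\begin{proof}
Take $r=1$, $s=m(R/A)$ and $g=n(u)m(1/R)$, with $m(1/R)$ embedded at all real places. With the indicator of $\cL$ at the finite places, $\theta(g,h;\Psi_s)$ is $A^{-p/2}R^{-O(1)}$ times a constant multiple of
\[\sum_{x\in\cL}\psi(uQ(x))\exp\bigl(-\pi|x_+|^2/A^2-\pi(|x_-|^2+|x|_*^2)/R^2\bigr).\]
By Fourier inversion in $u$, Lemma~\ref{majorant} and \eqref{short}, the count is
\[\ll R^{O(1)}A^{N/2}\int_{F\backslash\A}E(gs,w/2)\,du.\]
As $w/2>1$, this constant term is $\ll y^{1-w/2}$ with $y=A^{-2}R^{2-2d}$. The result follows from $N/2+w=p$.
\end{proof}

\subsection{The Mehler kernel}
Let $\fh_\alpha$ be the orthonormal Hermite functions on $\RR^p$, and put $t=(\ell-1)/(\ell+1)$, so that $t^\ell\asymp1$. Mehler's formula reads
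\[\sum_\alpha t^{|\alpha|}\fh_\alpha(x)\fh_\alpha(x')=\Bigl(\frac2{1-t^2}\Bigr)^{p/2}\exp\Bigl(-\frac{\pi\ell}2|x-x'|^2-\frac\pi{2\ell}|x+x'|^2\Bigr).\]
From now on $s=m(a)\in\Symp_4(\RR)$, where the symmetric matrix $a$ has eigenvalue $\ell^{1/2}$ on $(1,-1)$ and $\ell^{-1/2}$ on $(1,1)$. Thus $\|s\|=\ell^{1/2}$. Write $\lambda=(c_1,c_2,d_1,d_2)$ as the pair $\lambda_1=(c_1,d_1)$, $\lambda_2=(c_2,-d_2)$. Then
\begin{equation}\label{snorm}
|\lambda s|^2=\frac\ell2|\lambda_1-\lambda_2|^2+\frac1{2\ell}|\lambda_1+\lambda_2|^2.
\end{equation}
Let $\iota(g_1,g_2)\in\Symp_4$ act by $(\lambda_1g_1,\lambda_2g_2)$. Under this embedding the Weil representation restricts to $\omega\otimes\bar\omega$. For fixed $\varphi,\varphi'$ we obtain
\begin{equation}\label{kernel}
\begin{split}
\cK_h(g_1,g_2)&:=\sum_\alpha t^{|\alpha|}\theta(g_1,h;\fh_\alpha,\varphi)\overline{\theta(g_2,h;\fh_\alpha,\varphi')}\\
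&\phantom{:}=(1-t^2)^{-p/2}\,\theta(\iota(g_1,g_2),h;\Psi_s).
\end{split}
\end{equation}

Let $g_1,g_2\in\cF_T$ with $1\leq T\leq\ell$. In the sum $\cN(\iota(g_1,g_2),s)$ fix $\lambda_1$. By \eqref{siegel}, the admissible vectors $\lambda_2g_2$ form a lattice whose minimum is $\gg1$ once the component at $v_0$ is stretched by $\ell^{1/2}$. By \eqref{snorm}, the sum over $\lambda_2$ is therefore $O(1)$, and \eqref{short} gives $\cN\ll T^{1/2}$. Lemma~\ref{majorant} now yields
\begin{equation}\label{kernelbound}
\cK_h(g_1,g_2)\ll\ell^{N/2}T^{q/2}\hgt(\iota(g_1,g_2)s)^{w/2}.
\end{equation}

\begin{lemma}\label{doubling}
For $\sigma>3/2$, $T\geq1$ and $g_1\in\cF_T$,
\[\int_{\cF_T}\hgt(\iota(g_1,g_2)s)^\sigma\,dg_2\ll_\sigma\ell^{2\sigma-3}+T^{2\sigma-1}\ell^{-1}.\]
The same holds with the roles of $g_1$ and $g_2$ exchanged.
\end{lemma}

\begin{proof}
We bound the integrand by $\sum_\Lambda H(\Lambda,\iota(g_1,g_2)s)^\sigma$. A Lagrangian is either the graph of some $\gamma\in\SL_2(F)$ or a sum of two lines.

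For a graph put $b=g_1^{-1}\gamma g_2$. Then $1/H$ is a product of local factors. These equal $\|b\|_v^2$ at the finite places and $2+\|b\|_v^2$ at the real places $v\neq v_0$. By \eqref{snorm} and the Cauchy--Binet formula, the factor at $v_0$ is
\[\tfrac14\bigl(\ell^2(\tr b-2)^2+\ell^{-2}(\tr b+2)^2+|b-b^{-1}|^2\bigr)\gg\ell^{-2}+|b-1|^2,\]
where we used $2(b-1)=(b-b^{-1})+(\tr b-2)$. The sum over $\gamma$ and the integral over $g_2$ unfold to at most an integral over $b\in\SL_2(\A)$. By \eqref{euler}, this is
\[\ll\int_{\SL_2(\RR)}(\ell^{-2}+|b-1|^2)^{-\sigma}\,db\ll\ell^{2\sigma-3}.\]

For $\Lambda=\Lambda_1\oplus\Lambda_2$, let $\vartheta$ be the angle at $v_0$ between $\Lambda_1g_1$ and $\Lambda_2g_2$. Then \eqref{snorm} gives
\[H(\Lambda,\iota(g_1,g_2)s)=\frac{H(\Lambda_1,g_1)H(\Lambda_2,g_2)}{1+\frac14(\ell-\ell^{-1})^2\sin^2\vartheta}.\]
The set $\cF_T$ is right $\SO(2)$-invariant, and averaging over $\vartheta$ saves a factor $\ell$. So these Lagrangians contribute
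\[\ll\ell^{-1}E(g_1,\sigma)\int_{\cF_T}E(g_2,\sigma)\,dg_2\ll\ell^{-1}T^{2\sigma-1}.\]
The argument is symmetric in $g_1$ and $g_2$.
\end{proof}

\subsection{The low range}
Since $w\geq3$ and $\hgt\gg1$, we may apply Lemma~\ref{doubling} to \eqref{kernelbound} with $\sigma=w/2+\eps$. By Schur's test, for $1\leq T\leq\ell$ the kernel $\cK_h$ has operator norm on $L^2(\cF_T)$
\[\ll\ell^{N/2+\eps}T^{q/2}\bigl(\ell^{w-3}+T^{w-1}\ell^{-1}\bigr)\leq\ell^{p-3+\eps}T^{q/2}(1+T^2/\ell).\]
Let $\mathcal{E}_n$ be the span of the $\fh_\alpha$ with $|\alpha|=n$. For $\varphi'=\varphi$, \eqref{kernel} is a sum of positive operators of rank one, and it does not depend on the orthonormal basis chosen in each $\mathcal{E}_n$. Hence
\begin{equation}\label{low}
\int_{\cF_T}|\theta(g,h;\fh,\varphi)|^2\,dg\ll\ell^{p-3+\eps}T^{q/2}(1+T^2/\ell)\|\fh\|_2^2,\qquad\fh\in\mathcal{E}_n,\quad n\leq\ell.
\end{equation}
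Fix a small $\delta>0$. As $\fh_Y\in\mathcal{E}_\ell$, this proves Theorem~\ref{thm4} for $T\leq\ell^{1/2+\delta}$, up to a factor $\ell^{2\delta}$.

\subsection{The high range}
Let $T\geq\ell^{1/2+\delta}$, and let $I(T)$ be the integral of $|\theta_Y|^2$ over $\cF_{2T}\setminus\cF_T$. Put $R=T^\eta$ and $A=(\ell/T)^{1/2}\leq\ell^{1/4}$, with $\eta>0$ small in terms of $\delta$.

The region is covered by the elements $g=n(u)m(\sqrt y)\kappa$, where $u\in F\backslash\A$, $y\asymp T$, and $\kappa$ lies in a fixed compact set with $\kappa_{v_0}\in\SO(2)$. The measure is $\ll du\,y^{-2}dy\,d\kappa$. With $\hat x=x_+/|x_+|$ we have
\[\theta_Y(g,h)=y^{N/4}\sum_{0\neq x\in\cL}\psi(uQ(x))\,Y(\hat x)\rho(\sqrt y|x_+|)\,e^{-\pi y|x_-|^2}\varphi_\kappa(x),\qquad\varphi_\kappa(x)\ll e^{-c|x|_*^2},\]
for a fixed lattice $\cL$. Since $(\log\rho)''\leq-2\pi$, Stirling's formula gives
\begin{equation}\label{radial}
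\rho(a)\ll\ell^{-(p-1)/4}e^{-\pi(a-a_0)^2},\qquad a_0=(\ell/2\pi)^{1/2}.
\end{equation}
At the cost of $O(T^{-10})$ in $I(T)$, we may therefore restrict to the set $\cX$ of nonzero $x\in\cL$ with
\[\bigl|\sqrt y|x_+|-a_0\bigr|\leq R\ \text{ for some }y\asymp T,\qquad|x_-|\leq RT^{-1/2},\qquad|x|_*\leq R.\]
By \eqref{product}, $\cX$ is empty unless $T\ll R^{2d}\ell$, which we now assume. Then $R\ll\ell^{2\eta}$ and $A\gg R^{-d}$, and $|x|\asymp|x_+|\asymp A$ on $\cX$.

Let $\nu(x)=\#(Fx\cap\cX)$. We claim that
\begin{align}
\label{claim1}\sum_{x\in\cX,\ Q(x)=\mu}\nu(x)&\ll\ell^\eps R^{O(1)}A^{p-2}\qquad(\mu\in F),\\
\label{claim2}\sum_{x\in\cX}\frac{|Y(\hat x)|^2}{\nu(x)}&\ll\ell^{p-2}.
\end{align}

We first prove \eqref{claim1}. By the finiteness of the class number and the unit theorem, each line in $V$ has a generator $x_0\in\cL$ of size $\asymp1$ at every real place $v\neq v_0$, such that $Fx_0\cap\cL\subset\mathfrak{c}x_0$ for a fixed fractional ideal $\mathfrak{c}$. Put $a=|x_0|\gg1$. If $x=\beta x_0\in\cX$, then $|\beta|_*\ll R$ and $R^{1-d}\ll|\beta|\ll A/a$. Hence
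\[a\ll R^dA,\qquad|(x_0)_-|\ll R^d,\qquad\nu(x)\ll R^{O(1)}A/a.\]
If also $Q(x)=\mu$, then $\mu=\beta^2Q(x_0)$, so the divisor bound leaves $O(\ell^\eps)$ values for $Q(x_0)$. By Lemma~\ref{count}, a dyadic range of $a$ contains $\ll\ell^\eps R^{O(1)}a^{p-2}$ such generators. Each line has at most two points with $Q(x)=\mu$. Summing over the dyadic ranges gives \eqref{claim1}.

The left side of \eqref{claim2} is a sum over the lines that meet $\cX$. Choose one $x\in\cX$ on each. The reproducing kernel of $\cH_\ell$ at two points at angle $\vartheta$ is $\ll\ell^{p-2}\min(1,(\ell\sin\vartheta)^{1-p/2})$ \cite[\S7.33]{Sz}. By duality and Schur's test, it suffices to show for each $x$ that
\begin{equation}\label{angles}\sum_{x'\neq x}\bigl(\ell\sin\vartheta(\hat x,\hat x')\bigr)^{1-p/2}\ll1.\end{equation}
Applying \eqref{product} to $x\wedge x'\neq0$, we get
\[R^{2-2d}\ll|x\wedge x'|\ll A^2\sin\vartheta+ART^{-1/2}\leq A^2\sin\vartheta+R\ell^{-\delta}.\]
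Thus $\sin\vartheta\gg R^{-2d}\ell^{-1/2}$. The number of $x'$ with $\sin\vartheta\leq\Delta$ is $\ll R^{O(1)}(1+A)(1+A\Delta)^{p-1}$. Summing over dyadic $\Delta$ and using $A\leq\ell^{1/4}$, we bound the left side of \eqref{angles} by $R^{O(1)}\ell^{1-p/4}\ll1$. This proves \eqref{claim2}.

Now apply Parseval's identity in $u$, and then Cauchy--Schwarz with the weights $\nu(x)$ on each quadric $Q(x)=\mu$. By \eqref{claim1}, the restricted series has mean square in $u$
\[\ll T^{N/2}\ell^\eps R^{O(1)}A^{p-2}\sum_{x\in\cX}\frac{|Y(\hat x)|^2}{\nu(x)}\rho(\sqrt y|x_+|)^2.\]
By \eqref{radial}, $\int_{y\asymp T}\rho(\sqrt y|x_+|)^2y^{-2}\,dy\ll T^{-1}\ell^{-p/2}$. With \eqref{claim2} we conclude that
\[I(T)\ll\ell^\eps R^{O(1)}T^{N/2-1}A^{p-2}\ell^{p/2-2}=R^{O(1)}\ell^{p-3+\eps}T^{q/2}.\]
This holds for $T\ll R^{2d}\ell$, and $I(T)\ll T^{-10}$ otherwise. We sum over dyadic $T$ and take $\delta$ and $\eta$ small in terms of $\eps$. The proof of Theorem~\ref{thm4} is complete.

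\section{Proof of Theorems~\ref{thm1} and \ref{thm2}}

\subsection{Upper bounds}
Choose a compact $\Omega$ with $\Gamma\Omega=G$. Let $\Phi\in\cA_\ell$ with $\|\Phi\|_2=1$, and take $f_j$ from Lemma~\ref{invert}, so that $\|f_j\|_2^2\ll\ell^{3-p}$. We have
\[|\Theta(f_j,\varphi_j)(h)|=\max_{\|Y\|=1}|\langle\theta_Y(\cdot,h),f_j\rangle|.\]
Cauchy--Schwarz and Theorem~\ref{thm4} with $T=\infty$ give the upper bound in \eqref{main-all}.

Let $\Phi$ be a Hecke eigenform. By Lemma~\ref{cusp}, the $L^2$-norm of $f_j$ on $\{\hgt\gg T\}$ is $\ll\ell^{(3-p)/2+\eps}T^{-1/2}$. We split the inner product into dyadic ranges $\hgt\asymp T\leq\ell$ and the range $\hgt>\ell$, which we count as $T=\ell$. By Theorem~\ref{thm4}, each range contributes
\begin{equation}\label{dyadic}\ll\ell^\eps T^{q/4-1/2}.\end{equation}
The sum over $T$ is $\ll\ell^{e(q)+\eps}$. This proves the upper bound in \eqref{main-hecke}, and Theorem~\ref{thm1}.

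\subsection{Lower bounds}
Fix $x\in V$ with $Q(x)$ totally positive. On its hyperboloid,
\[|\Xi|=\bigl(1+|x_-|^2/(x,x)\bigr)^{-(\ell+p-2)/2}.\]
This decreases with $\ell$, so $\|P_x\|_\infty\ll1$. Unfolding gives
\[\|P_x\|_2^2\ll\|P_x\|_1\ll\int_{\RR^q}(1+|u|^2)^{-\ell/2}\,du\ll\ell^{-q/2}.\]
As $\Gamma$ is neat, $-x\notin\Gamma x$. The submanifolds $\{x'_-=0\}$ of $G/K$, for $x'\in\Gamma x$, are therefore distinct, and they form a locally finite family. Fix $h$ that lies on the one for $x$ and on no other. There the term $x'=x$ of \eqref{poincare} has norm $1$, and the other terms add up to $O(e^{-c\ell})$. So $\|P_x\|_\infty\gg1$, which proves that $\cA_\ell\neq0$ and gives the lower bound in \eqref{main-all}.

Expand $P_x$ in an orthonormal basis $(\Phi_i)$ of Hecke eigenforms of $\cA_\ell$. By Cauchy--Schwarz,
\[\sum_i\|\Phi_i\|_\infty^2\geq\frac{\|P_x\|_\infty^2}{\|P_x\|_2^2}\gg\ell^{q/2}.\]
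There are $O(\ell)$ terms by Lemma~\ref{invert}, so $\|\Phi_i\|_\infty\gg\ell^{(q-2)/4}$ for some $i$. Also $\|\Phi_i\|_\infty\geq1$ for every $i$. The proof of Theorem~\ref{thm2} is complete.

\section{Proof of Theorem~\ref{thm3}}
Now $q=1$ and $w\geq4$. Let $R=\ell^{\eta'}$, with $\eta'>0$ small in terms of $\eta$, and keep the notation of the previous section. Let $\chi$ be a smooth function of $\hgt/R$ that equals $1$ on $\cF_R$ and vanishes outside $\cF_{2R}$. Its Lie derivatives are bounded. Put $\Phi^\flat=\sum_j\Theta(\chi f_j,\varphi_j)$. By \eqref{dyadic},
\begin{equation}\label{trunc}\|\Phi-\Phi^\flat\|_\infty\ll\ell^\eps R^{-1/4}.\end{equation}
We show that $|\Phi^\flat(h)|^2$ is nearly independent of $h$.

\subsection{Passage to the Mehler kernel}
Define $\mathcal{I}(\fh)=\sum_j\langle\theta(\cdot,h;\fh,\varphi_j),\chi f_j\rangle$. Comparing weights at $v_0$, we see that $\mathcal{I}$ vanishes on $\mathcal{E}_n$ for $n\neq\ell$.

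Let $\mathsf{R}$ be the raising operator at $v_0$. Its part acting on $x_-$ kills the Gaussian, so it acts through $\fh$ alone. The space $\mathcal{E}_\ell$ is the orthogonal sum of $\{\fh_Y\}$ and $\mathsf{R}\mathcal{E}_{\ell-2}$. The $\mathfrak{sl}_2$ commutation relation gives $\|\mathsf{R}\fh\|_2^2\gg\ell\|\fh\|_2^2$ on $\mathcal{E}_{\ell-2}$. The lowering operator kills $f_j$, so it takes $\chi f_j$ to a function that is $O(|f_j|)$ and supported in $\cF_{2R}$. Integration by parts and \eqref{low} give
\[|\mathcal{I}(\mathsf{R}\fh)|^2\ll\ell^{\eps-1}R^{1/2}\|\mathsf{R}\fh\|_2^2,\qquad\fh\in\mathcal{E}_{\ell-2}.\]
Let $\cK^{ij}_h$ be the kernel \eqref{kernel} for the pair $\varphi_i,\varphi_j$. Evaluating $\sum_\alpha t^{|\alpha|}|\mathcal{I}(\fh_\alpha)|^2$ in two ways, we obtain
\begin{equation}\label{quadratic}
|\Phi^\flat(h)|^2=t^{-\ell}\sum_{i,j}\iint\overline{(\chi f_i)(g_1)}\,(\chi f_j)(g_2)\,\cK^{ij}_h(g_1,g_2)\,dg_1\,dg_2+O(\ell^{\eps-1}R^{1/2}).
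\end{equation}
We write $g=\iota(g_1,g_2)$ and split the integral according to the size of $\hgt(gs)$.

\subsection{Small height}
If $\hgt(gs)\leq\ell^2/R^2$, then $\hgt(gs)^{w/2}\leq(\ell/R)\hgt(gs)^{(w-1)/2}$. We use \eqref{kernelbound}, Lemma~\ref{doubling} with $\sigma=(w-1)/2+\eps>3/2$, and Schur's test. This part of \eqref{quadratic} is
\[\ll\ell^{3-p}\cdot\ell^{N/2+\eps}R^{1/2}\cdot\frac\ell R\bigl(\ell^{w-4}+R^{w-2}\ell^{-1}\bigr)\ll\ell^\eps R^{-1/2}.\]

\subsection{Large height}
Let $\hgt(gs)>\ell^2/R^2$. Choose $\gamma$, measurably in $g$, so that $\gamma gs$ has the shape \eqref{siegel}. Let $\lambda$ be row $2+j$ of $\gamma$. Then $|\lambda gs|\ll y_j^{-1/2}$, so $\|\lambda g\|\ll(\ell/y_j)^{1/2}$. On the other hand $\|\lambda g\|\gg R^{-1/2}$, because $g_1,g_2\in\cF_{2R}$. Hence $y_j\ll\ell R$ for both $j$. Since $y_1y_2\gg\ell^2/R^2$, it follows that $y_j\gg\ell/R^3$.

We apply \eqref{terms} at $\gamma g$. By the above and \eqref{dual},
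\[B_+\gg\ell R^{-3},\qquad B_-\geq\ell^{-1}B_+\gg R^{-3},\qquad\det B_\pm\ll\ell^{O(1)}.\]
The term $X=0$ is independent of $h$. The other terms add up to $\ell^{O(1)}e^{-cR}$ unless some nonzero $x\in\cL$ satisfies
\begin{equation}\label{special}|x_+|\leq R^2\ell^{-1/2},\qquad|x_-|\leq R^2,\qquad|x|_*\leq R^2.\end{equation}
As $h$ varies in $\Omega$, only $R^{O(1)}$ vectors can satisfy \eqref{special}. By \eqref{product}, such a vector has $|x|\gg R^{2-2d}$. So it spans a negative line, that is, a point of $G/K$, and this point is at distance $O(R^{2d}\ell^{-1/2})$ from $hK$. Let $\mathcal{Z}_\ell$ be the image of these points in $M$. For small $\eta'$ it has $O(\ell^\eta)$ elements.

\subsection{Conclusion}
Let $U$ be the union of the balls of radius $R^{2d+1}\ell^{-1/2}$ about $\mathcal{Z}_\ell$. Combining \eqref{trunc}, \eqref{quadratic} and Theorem~\ref{thm1}, we find a constant $C_\Phi\ll\ell^\eps$ such that
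\[|\Phi(z)|^2=C_\Phi+O(\ell^\eps R^{-1/4}),\qquad z\notin U.\]
The set $U$ has volume $\ll R^{O(1)}\ell^{-p/2}$, and $|\Phi|^2\ll\ell^\eps$ on it. Integrating over $M$ gives $C_\Phi=1+O(\ell^\eps R^{-1/4})$, which proves \eqref{pointwise}. In a ball of radius at least $\ell^{-1/2+\eta}$, the set $U$ has relative volume $\ll R^{O(1)}\ell^{-p\min(\eta,1/2)}$. This gives the second claim, and the proof of Theorem~\ref{thm3} is complete.

\end{document}
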